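\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Sharp transition for long-range operators]{The Sharp Arithmetic Transition for Long-Range Quasi-Periodic Operators with Liouvillean Frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine where Anderson localization ends for quasi-periodic operators with cosine potential and any finite-range hopping that connects the lattice. For every irrational frequency $\alpha$ and almost every phase, the operator is localized where its smallest nonnegative Lyapunov exponent exceeds $\beta(\alpha)$, and its spectrum is purely singular continuous where this exponent lies in $(0,\beta(\alpha))$. The second statement is a sharp Gordon theorem for difference equations of arbitrary order. It rests on a simplicity theorem for Lyapunov exponents at complex energies. For arbitrary analytic hopping we give a criterion in terms of periodic traces, which yields the same transition for generic hopping. As an application, we obtain the optimal arithmetic condition for reducibility of Schr\"odinger cocycles with trigonometric polynomial potential.
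\end{abstract}

\maketitle

\section{Motivations and main results}

This paper deals with the long-range quasi-periodic operator on $\ell^2(\Z)$
\begin{equation}\label{lr}
(\cL_\varphi\psi)_m=\sum_{k\in\Z}V_k\psi_{m-k}+2\cos2\pi(\varphi+m\alpha)\psi_m ,
\end{equation}
where $\alpha\in\R\setminus\Q$, $\varphi\in\T=\R/\Z$ and $V_{-k}=\overline{V_k}$. We write $e(\theta)=e^{2\pi i\theta}$ and regard functions of $\theta\in\T$ also as functions of $z=e(\theta)$. The symbol $V=\sum V_kz^k$ is assumed holomorphic for $|\ln|z||<r$. If $V$ is a trigonometric polynomial we take $r=\infty$, and we call $V$ \emph{primitive} if $\gcd\{k:V_k\ne0\}=1$.

By Aubry duality, \eqref{lr} has the same spectrum $\Sigma$ and density of states $N$ as the Schr\"odinger operator with potential $V(\theta+m\alpha)$. The latter generates the cocycle
$$
A_E(\theta)=\begin{pmatrix}E-V(\theta)&-1\\1&0\end{pmatrix},\qquad
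A_E^{(m)}(\theta)=A_E(\theta+(m-1)\alpha)\cdots A_E(\theta).
$$
Let $L(E,y)$ be its Lyapunov exponent on the circle $|z|=e^y$. Put $L(E)=L(E,0)$ and
$$
\gamma(E)=\sup\{y\in[0,r):L(E,y)=L(E)\}.
$$
An energy $E\in\Sigma$ is \emph{subcritical} if $\gamma(E)>0$. For a trigonometric polynomial of degree $D$ and real $E$, the multiplicative Jensen formula of \cite{GJYZ} says that $\gamma(E)$ is the smallest nonnegative Lyapunov exponent of the equation $\cL_\varphi\psi=E\psi$, which has order $2D$.

The arithmetic of $\alpha$ enters through
$$
\beta=\beta(\alpha)=\limsup_{n\to\infty}\frac{\ln q_{n+1}}{q_n}\in[0,\infty],
$$
where $p_n/q_n$ are the convergents of $\alpha$. We say that $\cL_\varphi$ has \emph{Anderson localization} on a Borel set if the corresponding spectral subspace has a basis of exponentially decaying eigenfunctions. Our question is how large $\beta$ can be before localization is lost.

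\subsection{Review of earlier results}

\subsubsection{Schr\"odinger operators.}
Gordon \cite{G} discovered that very good periodic approximation excludes eigenvalues. For the almost Mathieu operator, Avila and Jitomirskaya \cite{AJ1} proved localization when the Lyapunov exponent exceeds $16\beta/9$. Avila, You and Zhou \cite{AYZ} then showed that the transition for almost every phase takes place exactly at $\beta$, and Jitomirskaya and Liu \cite{JL} made the set of phases explicit. Thresholds for all phases are given in the recent preprints \cite{X1,X2}.

The sharp transition was extended to analytic potentials at energies of acceleration one by Ge and Jitomirskaya \cite{GJ1}, who also settled the Diophantine case for every acceleration \cite{GJ2}. For second order equations the delocalization half is very robust: see \cite{JK2}.

\subsubsection{Long-range operators.}
For small analytic $V$, localization of \eqref{lr} was proved for Diophantine $\alpha$ by Bourgain and Jitomirskaya \cite{BJ1}; see also \cite{AJ2}. You and Zhou \cite{YZ} derived it from reducibility for $\beta<\infty$, using their embedding theorem and the results of \cite{HY}, and pointed out that the optimal condition was unknown. Han and Schlag \cite{HS} treated finite-range hopping with Diophantine frequency throughout the regime of positive exponents. Monotone potentials are considered in \cite{C}.

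All these results give sufficient conditions for localization. We know of no matching delocalization theorem for \eqref{lr} outside the almost Mathieu family.

\subsubsection{Comparison of the two cases.}
Gordon's argument uses the Cayley--Hamilton theorem for $2\times2$ transfer matrices, and there is only one exponent to compare with $\beta$. For order $2D$, the approximation errors grow with the largest exponents, while the expected threshold is the smallest one.

This is not just a technical loss. The amplitude for tunnelling over a distance $q_n$ is a sum over $D$ channels. When several channels have the smallest exponent, their contributions can cancel, and the threshold then really moves (Remark \ref{imprim}). Our main task is to show that systematic cancellation happens only when the lattice splits.

\subsection{The sharp transition.}
A set is \emph{polar} if it has zero logarithmic capacity. Our main result is the following.

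\begin{Theorem}\label{main}
Let $V$ be a primitive trigonometric polynomial and $\alpha\in\R\setminus\Q$. Then for almost every $\varphi$:
\begin{enumerate}
\item $\cL_\varphi$ has Anderson localization on $\{E\in\Sigma:\gamma(E)>\beta\}$.
\item $\cL_\varphi$ has no eigenvalues in $\{E\in\Sigma:\gamma(E)<\beta\}$, and its spectrum is purely singular continuous on $\{E\in\Sigma:0<\gamma(E)<\beta\}$.
\end{enumerate}
Moreover, a single polar set contains all eigenvalues with $\gamma(E)<\beta$ of all the operators $\cL_\varphi$, $\varphi\in\T$.
\end{Theorem}

\begin{Remark}
Nothing is assumed about the size, range or symmetry of the hopping, or about the multiplicity of the exponents. The new half is (2). Part (1) follows the reducibility approach of \cite{YZ,AYZ,JK1} and relies on \cite{A2,A3,HY}.
\end{Remark}

\begin{Remark}\label{imprim}
If $V(\theta)=W(g\theta)$ with $W$ primitive, then $\cL_\varphi$ is a direct sum of $g$ operators with symbol $W$ and frequency $g\alpha$. So the theorem covers every nonconstant trigonometric polynomial, with threshold $\beta(g\alpha)/g$. This can be smaller than $\beta$. For $g=2$ it equals $\beta/2$ if every $q_n$ with $q_{n+1}>3q_n$ is odd.
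\end{Remark}

\begin{Remark}
We make no claim at $\gamma=\beta$, where both behaviours occur already for the almost Mathieu operator \cite{AJZ}. Where $\gamma=0$ we exclude eigenvalues if $\beta>0$, but we do not study the continuous spectrum.
\end{Remark}

\subsection{Arbitrary analytic hopping.}
Let $\widetilde A_E^{(q_n)}$ be the product $A_E^{(q_n)}$ formed with $p_n/q_n$ in place of $\alpha$. Its trace is $1/q_n$-periodic, so
$$
\tr\widetilde A_E^{(q_n)}(z)=P_n(E,z^{q_n}),\qquad P_n(E,Z)=\sum_{j\in\Z}a_{n,j}(E)Z^j .
$$
For real $E$ we have $a_{n,-j}=\overline{a_{n,j}}$, and we define
$$
\tau(E)=\limsup_{n\to\infty}\frac1{q_n}\ln\Big(q_{n+1}\sup_{j\ge1}|a_{n,j}(E)|\Big).
$$

\begin{Theorem}\label{crit}
Let $V$ be real analytic and $\beta<\infty$. Then:
\begin{enumerate}
\item For almost every $\varphi$, $\cL_\varphi$ has Anderson localization on the set $\{E:L(E)=0,\ \tau(E)<0\}$.
\item For every $\varphi$, each eigenvalue $E$ of $\cL_\varphi$ satisfies $L(E)=0$ and $\tau(E)\le0$.
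\item If $L(E)=0$, then $\tau(E)\le\beta-\gamma(E)$. If also $\gamma(E)<r$, and $\kappa$ is the slope of $L(E,\cdot)$ just to the right of $\gamma(E)$, then $\tau(E)\ge\beta-\kappa\gamma(E)$.
\end{enumerate}
\end{Theorem}

For $\kappa=1$ this is already the sharp transition, with eigenvalues excluded for all phases. The gap left for $\kappa\ge2$ closes generically. For $r<\infty$, let $X_r$ be the Banach space of real $V$ with $\sum|V_k|e^{r|k|}<\infty$.

\begin{Corollary}\label{generic}
Let $0<\beta<\infty$. For $V$ in a dense $G_\delta$ subset of $X_r$ and almost every $\varphi$, $\cL_\varphi$ has Anderson localization on $\{E\in\Sigma:\gamma(E)>\beta\}$ and no eigenvalues in $\{E\in\Sigma:\gamma(E)<\min(\beta,r)\}$.
\end{Corollary}

We do not characterize the symbols of infinite range for which this conclusion fails.

\subsection{A simplicity theorem.}
Let $V$ be a trigonometric polynomial of degree $D\ge1$, and let $E$ lie in the upper half-plane $\C_+$. There are continuous functions $0<y_1(E)\le\dots\le y_D(E)$ such that
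\begin{equation}\label{kinks}
L(E,y)=\ln|V_D|+\sum_{j=1}^D\max(y,y_j(E)),\qquad y\ge0;
\end{equation}
see Lemma \ref{zeros}. They play the role of the positive exponents of \eqref{lr}, and $y_1=\gamma$. The key to Theorem \ref{main} is the following result.

\begin{Theorem}\label{simple}
If $V$ is primitive and $\beta>0$, then $y_1(E)<\dots<y_D(E)$ on an open and dense subset of $\C_+$.
\end{Theorem}

The idea is that a multiple exponent on an open set forces two zeros of $P_n(E,\cdot)$ to have an almost constant ratio. This relation propagates to large $E$, where it contradicts primitivity. A related separation problem, for real energies and Diophantine $\alpha$, is solved by a different and local argument in \cite{GJ2}.

\subsection{An application to reducibility.}
In \cite{YZ}, cocycles close to constant with Diophantine rotation number are shown to be reducible when their strip of analyticity is wide enough compared with $\beta$. We obtain the exact condition, without closeness to a constant.

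\begin{Corollary}\label{dyn}
Let $V$ be a primitive trigonometric polynomial. The cocycle $(\alpha,A_E)$ is analytically reducible for $N$-almost every $E\in\Sigma$ with $\gamma(E)>\beta$. Outside a polar set, it is not reducible at any $E\in\Sigma$ with $\gamma(E)<\beta$.
\end{Corollary}

\noindent\textit{Outline of the paper.} Section 2 collects the facts we use. Theorem \ref{simple} is proved in Section 3 and Theorem \ref{crit} in Section 4. They are combined in Section 5.

\section{Preliminaries}

\subsection{Continued fractions.}
We abbreviate $q=q_n$, and $o(q)$ refers to $n\to\infty$. With $\|\cdot\|_\T$ the distance to $\Z$, we have
\begin{equation}\label{cf}
\frac1{2q_{n+1}}\le\|q_n\alpha\|_\T=\min_{0<|k|<q_{n+1}}\|k\alpha\|_\T\le\frac1{q_{n+1}} .
\end{equation}

\subsection{The Lyapunov exponent.}
We use the following known facts.
\begin{itemize}
\item[(L1)] The exponent is jointly continuous in the frequency and in $(E,V,y)$ at every irrational frequency, rational approximants being allowed \cite{BJ2,AJS}.
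\item[(L2)] $L(E,\cdot)$ is convex and piecewise affine with integer slopes. It is even if $E$ is real \cite{A1}.
\item[(L3)] If $E\in\C\setminus\Sigma$, then $L(E)>0$ and $L(E,\cdot)$ is constant near $0$. If $E\in\Sigma$ and $\gamma(E)>0$, then $L(E)=0$ \cite{A1}.
\end{itemize}
In particular $L(E,y)\ge L(E)$ for all $E$ and $y$.

\subsection{The rotation number.}
Let $\rho(E)\in[0,1/2]$ be the fibered rotation number. Since $N((-\infty,E])=1-2\rho(E)$, the map $\rho$ sends $N$ to twice the Lebesgue measure on $[0,1/2]$.

Let $\mathcal D$ be the set of $x\in[0,1/2]$ with the following two properties: $\|2x-k\alpha\|_\T\ge c(1+|k|)^{-2}$ for some $c>0$ and all $k\in\Z$, and $\|2q_nx\|_\T\ge q_n^{-2}$ for all large $n$. It has full measure. By gap labelling, $\rho$ is injective on $\rho^{-1}(\mathcal D)$. We write $R_x$ for the rotation by $2\pi x$.

\begin{Proposition}[\cite{A2,A3,HY,YZ}]\label{rot}
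If $E$ is subcritical and $\rho(E)\in\mathcal D$, there are analytic $B:\T\to SL(2,\R)$ and $\phi:\T\to\R$ with $\int\phi=\rho(E)$ and
$$
A_E(\theta)=B(\theta+\alpha)R_{\phi(\theta)}B(\theta)^{-1}.
$$
\end{Proposition}

Indeed, by Avila's almost reducibility theorem (\cite[Theorem 1.1]{A2} for $\beta>0$, and \cite{A3} in general), conjugates of the cocycle converge to a constant on a fixed strip. Their rotation numbers are still Diophantine with respect to $\alpha$. So \cite[Theorem 1.4(1)]{YZ}, whose smallness condition does not involve the Diophantine constants, conjugates the cocycle to rotations over $\R/2\Z$.

This gives an invariant positive quadratic form $Q(\theta)$. Replace it by $Q(\theta)+Q(\theta+1)$, normalize its constant determinant to $1$, and take $B=Q^{-1/2}$. As $B$ is homotopic to a constant, it preserves the rotation number.

\subsection{Aubry duality.}
Let $\psi\in\ell^2(\Z)$ and $u=\sum\psi_mz^m$. Then $\cL_\varphi\psi=E\psi$ if and only if $U(\theta)=(u(\theta),e(-\varphi)u(\theta-\alpha))^T$ satisfies
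\begin{equation}\label{bloch}
A_E(\theta)U(\theta)=e(\varphi)U(\theta+\alpha).
\end{equation}
Every $L^2$ solution of \eqref{bloch} has this form. If $\mu_\varphi$ is the spectral measure of $\cL_\varphi$ and $\delta_0$, then
\begin{equation}\label{dos}
\int_\T\mu_\varphi\,d\varphi=N,
\end{equation}
since both sides have the same moments. By the Thouless formula and $L\ge0$, the measure $N$ has finite logarithmic energy. Hence it vanishes on polar sets.

\subsection{Periodic approximation.}
The next lemma is essentially contained in Avila's proof of the quantization of acceleration \cite{A1}; see also \cite{JM}.

\begin{Lemma}\label{per}
Locally uniformly in $E\in\C$ and $|y|<r$, and uniformly in $|z|=e^y$, $j\in\Z$ and real $|\xi|\le1/q_{n+1}$, we have
\begin{align}
\|A_E^{(q)}(z)\|+\|\widetilde A_E^{(q)}(z)\|+|a_{n,j}(E)|e^{jqy}&\le e^{qL(E,y)+o(q)},\label{up}\\
\|A_E^{(q)}(e(\xi)z)-\widetilde A_E^{(q)}(z)\|&\le q_{n+1}^{-1}e^{qL(E,y)+o(q)},\label{tel}\\
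1+\max_{|Z|=e^{qy}}|P_n(E,Z)|&\ge e^{qL(E,y)-o(q)}.\label{low}
\end{align}
If $L(E,\cdot)$ is positive and affine with slope $j$ near $y$, then
\begin{equation}\label{vertex}
\frac1q\ln|a_{n,j}(E)|\longrightarrow L(E,y)-jy .
\end{equation}
\end{Lemma}

\begin{proof}
Fix $\epsilon>0$. By unique ergodicity \cite{F}, for each $(E,y)$ there is $m$ with $\sup_{|z|=e^y}\|A_E^{(m)}(z)\|<e^{m(L(E,y)+\epsilon)}$. This condition is open in $(E,y)$ and in the frequency used to form the product. So on compact sets, and for all frequencies near $\alpha$, products of any length $l$ are bounded by $Ce^{l(L(E,y)+\epsilon)}$. With Cauchy's estimate this gives \eqref{up}.

Corresponding factors in \eqref{tel} differ by $O(1/q_{n+1})$, so \eqref{tel} follows by telescoping. The exponent at frequency $p_n/q_n$ is $1/q$ times the mean logarithm of the spectral radius of $\widetilde A_E^{(q)}$. That radius is at most $1+|P_n|$, so (L1) gives \eqref{low}.

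For the last statement, apply \eqref{up} at $y\pm t$ with $t>0$ small. We get $|a_{n,i}|e^{iqy}\le e^{qL(E,y)-|i-j|tq+o(q)}$ for all $i$. Thus the terms with $i\ne j$ cannot account for \eqref{low}, and \eqref{vertex} follows.
\end{proof}

\section{Proof of Theorem \ref{simple}}

In this section $V$ is a trigonometric polynomial of degree $D\ge1$.

\subsection{Zeros of the periodic trace.}
Each $a_{n,j}$ is a polynomial in $E$ of degree at most $q$, and $a_{n,j}=0$ for $|j|>D$. The coefficients $a_{n,\pm D}$ do not depend on $E$ and have modulus $|V_D|^q$. Hence
\begin{equation}\label{factor}
P_n(E,Z)=a_{n,D}Z^{-D}\prod_{j=1}^{2D}(Z-Z_j),\qquad Z_j=Z_{n,j}(E).
\end{equation}
If some $|Z_j|=1$, then $E$ belongs to the spectrum of a self-adjoint periodic operator. For large $|E|$, $P_n=E^q(1+o(1))$ on the unit circle. Therefore, for every $E\in\C_+$, exactly $D$ zeros lie outside the unit circle. We number them so that $1<|Z_1|\le\dots\le|Z_D|$. Their symmetric polynomials are holomorphic in $\C_+$.

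Put $y_{n,j}=\frac1q\ln|Z_j|$. By Jensen's formula, for $y\ge0$ the mean of $\frac1q\ln|P_n|$ over $|Z|=e^{qy}$ is
$$
J_n(E,y)=\ln|V_D|+\sum_{j=1}^D\max(y,y_{n,j}(E)).
$$

\begin{Lemma}\label{zeros}
The functions $y_{n,j}$ converge locally uniformly in $\C_+$ to positive functions $y_j$ satisfying \eqref{kinks}.
\end{Lemma}

\begin{proof}
Let $E$ range over a compact subset of $\C_+$. By \eqref{factor}, $|P_n|\le4^De^{qJ_n}$ on $|Z|=e^{qy}$. Since $L(E,y)\ge L(E)>0$, \eqref{up} and \eqref{low} show that $J_n\to L$ uniformly for bounded $y\ge0$.

The bounds on the coefficients give $y_{n,D}\le Y-1$ for some constant $Y$. For $0\le k\le D$,
\begin{equation}\label{leg}
\min_{0\le y\le Y}\big(J_n(E,y)-ky\big)=\ln|V_D|+\sum_{k<j\le D}y_{n,j}(E).
\end{equation}
So the $y_{n,j}$ converge uniformly, and \eqref{kinks} holds. Finally $y_1>0$ by (L3).
\end{proof}

\subsection{Exponential rigidity.}
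We now show that this convergence is exponentially fast at Liouvillean scales. The following elementary lemma takes the place of the avalanche principle.

\begin{Lemma}\label{slow}
Let $M_k\in SL(2,\C)$, $t_k=\tr M_k\ne0$ and $F_k=M_k/t_k$. Suppose that $\|F_{k+1}-F_k\|\le\epsilon$ and $|t_k|^{-2}\le\epsilon$ for all $k\ge0$, where $\epsilon\le1/6$. Then
$$
\limsup_{m\to\infty}\frac1m\big|\ln\|F_{m-1}\cdots F_0\|\big|\le6\epsilon .
$$
\end{Lemma}

\begin{proof}
Let $v_{k+1}=F_kv_k$. Since $F_k^2=F_k-t_k^{-2}I$, for $k\ge1$ we have
$$
v_{k+1}-v_k=(F_k-F_{k-1})v_k-t_{k-1}^{-2}v_{k-1}.
$$
So $\max(\|v_k\|,\|v_{k-1}\|)$ grows by a factor at most $1+2\epsilon$ at each step.

As $\tr F_0=1$, we can choose $v_0\ne0$ with $\|v_0\|\le2\|v_1\|$. By induction, $\|v_{k+1}\|\ge(1-3\epsilon)\|v_k\|\ge\|v_k\|/2$ for all $k\ge1$. This gives the lower bound.
\end{proof}

For the rest of the section, fix $0<b<\beta$ and consider only the infinitely many $n$ with $q_{n+1}\ge e^{bq_n}$.

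\begin{Proposition}\label{rigid}
For each compact $K\subset\C_+$ there are $\sigma,C>0$ such that, for large $n$,
$$
\big|\ln|Z_{n,j}(E)|-qy_j(E)\big|\le Ce^{-\sigma q},\qquad E\in K,\quad1\le j\le D.
$$
\end{Proposition}

\begin{proof}
Let $4D\sigma=\min(b,\min_KL(E))$. Take $E\in K$ and $y\in[y_1(E)/2,Y]$ with
\begin{equation}\label{away}
q|y-y_{n,j}(E)|\ge e^{-\sigma q},\qquad1\le j\le D.
\end{equation}
On $|Z|=e^{qy}$ we have $|Z-Z_j|\ge\frac12e^{-\sigma q}\max(|Z|,|Z_j|)$ for $j\le D$, and $|Z-Z_j|\ge|Z|/2$ for $j>D$. Hence
$$
|P_n(E,Z)|\ge4^{-D}e^{-D\sigma q}e^{qJ_n(E,y)}=e^{q(L(E,y)-D\sigma)+o(q)} .
$$
On $|z|=e^y$, put $t=\tr A_E^{(q)}$ and $F=A_E^{(q)}/t$. By \eqref{up} and \eqref{tel},
\begin{align*}
|t(z)/P_n(E,z^q)-1|&\le e^{-(b-D\sigma)q+o(q)},\\
\|F(e(q\alpha)z)-F(z)\|&\le e^{-(b-2D\sigma)q+o(q)},\\
|t(z)|^{-2}&\le e^{-2(L(E)-D\sigma)q+o(q)}.
\end{align*}
All three bounds are below $e^{-\sigma q}$ for large $n$. The exponent of $A_E^{(q)}$ over the rotation by $q\alpha$ is $qL(E,y)$. So Lemma \ref{slow} and Birkhoff's theorem give
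\begin{equation}\label{LJ}
q|L(E,y)-J_n(E,y)|\le Ce^{-\sigma q}.
\end{equation}

The values of $y$ excluded by \eqref{away} have total length at most $2De^{-\sigma q}/q$. Both functions in \eqref{LJ} are $D$-Lipschitz in $y$, and constant on $[0,y_1(E)/2]$. So \eqref{LJ} holds on all of $[0,Y]$ with a larger $C$. We conclude by \eqref{leg} and the same identity for $L$.
\end{proof}

Outside a finite set of energies, the zeros are locally holomorphic in $E$. At such an energy, let $R_{ij}$ denote the germ of $Z_i/Z_j$. The next lemma shows that a ratio whose modulus is very close to $1$ can rarely move.

\begin{Lemma}\label{area}
For every $s>0$,
$$
\int_{\C_+}\ \sum_{1\le i\ne j\le D}\mathbf 1_{\{|\ln|R_{ij}||\le s\}}\Big|\frac{R_{ij}'}{R_{ij}}\Big|^2\,d\mathrm{Area}(E)\le C(D)\,qs .
$$
\end{Lemma}

\begin{proof}
The product of all $2D$ zeros is a nonzero constant. So
$$
\Phi(E,R)=\prod_{1\le i\ne j\le2D}(R-Z_i/Z_j)
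$$
is a polynomial, of degree at most $C(D)q$ in $E$. For all but finitely many $R$ we have $\Phi(\cdot,R)\not\equiv0$, and then the ratios together take the value $R$ at most $C(D)q$ times. The annulus $|\ln|R||\le s$ has mass $4\pi s$ for the measure $|R|^{-2}d\mathrm{Area}(R)$. The change of variables formula finishes the proof.
\end{proof}

\subsection{Large energies.}
This is the only place where primitivity is used.

\begin{Lemma}\label{large}
If $V$ is primitive, then $y_1(E)<\dots<y_D(E)$ for some $E\in\C_+$.
\end{Lemma}

\begin{proof}
Let $E=V_Dt^D$ with $t\to\infty$. Then $D$ roots of $V(z)=E$ tend to $0$, and the others are $z_l=e(l/D)t(1+o(1))$, $1\le l\le D$.

For $l\ne l'$ write $z=z_{l'}$ and $z_l=\xi ze^s$, where $\xi=e((l-l')/D)\ne1$ and $s\to0$. Let $k$ be the largest integer with $V_k(\xi^k-1)\ne0$. It exists because $V$ is primitive, and $1\le k<D$ because $V$ is real and $\xi^D=1$. Then
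$$
0=V(\xi ze^s)-V(z)=DV_Dz^Ds\,(1+o(1))+V_k(\xi^k-1)z^k(1+o(1)).
$$
So $s=c_{ll'}t^{k-D}(1+o(1))$ with $c_{ll'}\ne0$. Choose $\arg t$ so that $E\in\C_+$ and no $c_{ll'}t^{k-D}$ is purely imaginary. Along this ray, the numbers $\ln|z_l|$ are at least $c|t|^{1-D}$ apart.

Consider a circle $|z|=e^y$ with $y$ halfway between two consecutive ones. A point on it is at distance at least $c|t|^{2-D}$ from every $z_l$, and at least $c|t|$ from all of them but one. Hence $|E-V|\ge c|t|>3$ on a thin annulus around this circle.

On that annulus, the contraction principle gives a holomorphic solution of
$$
\lambda(z)=E-V(z)-1/\lambda(e(-\alpha)z),\qquad|\lambda-(E-V)|\le1 .
$$
The direction $(\lambda(e(-\alpha)z),1)^T$ is invariant and expanded, so $L(E,\cdot)$ is the circular mean of $\ln|\lambda|$. Its slope near $y$ is the winding number of $E-V$, which is the number of $z_l$ inside the circle. Thus each of the slopes $1,\dots,D-1$ occurs on an interval. By \eqref{kinks}, the $y_j$ are distinct.
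\end{proof}

\subsection{Proof of Theorem \ref{simple}.}
The set where the $y_j$ are distinct is open. By Lemma \ref{large} it contains a closed disc $U_0$. Suppose it is not dense.

In an open set disjoint from it, take a point where the number of distinct $y_j$ is maximal. The pattern of coincidences is constant near that point. So there are a closed disc $U\subset\C_+$ and a set $I$ of at least two indices such that, on $U$, the $y_i$ with $i\in I$ are equal to each other and different from the rest. Let $\Omega\Subset\C_+$ be a connected open set containing $U\cup U_0$, and take $\sigma$ from Proposition \ref{rigid} with $K=\overline\Omega$.

\medskip
\noindent\textbf{Step 1: an almost constant ratio.}
For large $n$, the polynomial
$$
G_n(E,X)=\prod_{i,j\in I,\ i\ne j}(X-R_{ij}(E))
$$
has coefficients holomorphic on $U$. By Proposition \ref{rigid}, $|R_{ij}|=1+O(e^{-\sigma q})$ there, so $R_{ji}=\overline{R_{ij}}+O(e^{-\sigma q})$. Hence the coefficients have imaginary parts $O(e^{-\sigma q})$. They are therefore constant up to $O(e^{-\sigma q})$ on the concentric disc $U'$ of half the radius.

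Let $\zeta_n$ be the radial projection to the unit circle of a root of $G_n$ at the centre of $U$. Then
\begin{equation}\label{const}
|G_n(E,\zeta_n)|\le Ce^{-\sigma q},\qquad E\in U'.
\end{equation}

\medskip
\noindent\textbf{Step 2: the defect.}
On $\Omega$ define
$$
g_{ij}=\ln\frac{|Z_i-\zeta_nZ_j|}{\max(|Z_i|,|Z_j|)}\le\ln2,\qquad
\Delta_n=-\frac1q\sum_{1\le i\ne j\le D}g_{ij}.
$$
Then $\Delta_n=S_n-T_n$, where
$$
S_n=\sum_{i\ne j}\max(y_{n,i},y_{n,j}),\qquad
T_n=\frac1q\ln\Big|\prod_{i\ne j}(Z_i-\zeta_nZ_j)\Big|.
$$
The product in $T_n$ is holomorphic. The function $S_n$ is continuous, and off a finite set it is locally a sum of maxima of harmonic functions. So both are subharmonic.

Moreover $S_n$ converges uniformly, $T_n\le S_n+C/q$, and $\Delta_n\to0$ on $U_0$. Thus a subsequence of $T_n$ converges in $L^1_{\rm loc}(\Omega)$. For subharmonic functions, convergence in $L^1_{\rm loc}$ implies convergence of the gradients in $L^1_{\rm loc}$; for both facts see \cite[Section 3.2]{H}. Passing to a further subsequence, we get $\Delta\in W^{1,1}_{\rm loc}(\Omega)$ with
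$$
\Delta_n\to\Delta\quad\text{and}\quad\nabla\Delta_n\to\nabla\Delta\quad\text{almost everywhere.}
$$
By the choice of $U_0$ and by \eqref{const},
\begin{equation}\label{two}
\Delta=0\ \text{ a.e.\ on }U_0,\qquad\Delta\ge\sigma\ \text{ a.e.\ on }U'.
\end{equation}

\medskip
\noindent\textbf{Step 3: $\nabla\Delta=0$ almost everywhere on $\{\Delta<\sigma/3\}$.}
We have $g_{ij}=\ln|R_{ij}-\zeta_n|$ where $|R_{ij}|<1$, and $g_{ij}=\ln|1-\zeta_n/R_{ij}|$ where $|R_{ij}|>1$. The set $|R_{ij}|=1$ is null unless the germ is constant. So almost everywhere
\begin{equation}\label{grad}
|\nabla g_{ij}|=\Big|\frac{R_{ij}'}{R_{ij}}\Big|\,e^{-|\ln|R_{ij}||}\,e^{-g_{ij}} .
\end{equation}

On $\Omega$ we always have $|\ln|R_{ij}||\le Cq$. At energies where $y_i=y_j$, Proposition \ref{rigid} gives $|\ln|R_{ij}||\le Ce^{-\sigma q}$. Apply Lemma \ref{area} with these two values of $s$. By Chebyshev's inequality, outside a set of area $Cq^{-2}+Cqe^{-\sigma q/3}$,
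\begin{equation}\label{speed}
\Big|\frac{R_{ij}'}{R_{ij}}\Big|\le q^2\ \text{ for all pairs},\qquad
\Big|\frac{R_{ij}'}{R_{ij}}\Big|\le e^{-\sigma q/3}\ \text{ if }y_i(E)=y_j(E).
\end{equation}
By the Borel--Cantelli lemma, almost every $E\in\Omega$ satisfies \eqref{speed} for all large $n$.

Fix such an $E$, at which also $\Delta_n(E)\to\Delta(E)<\sigma/3$. If $y_i(E)\ne y_j(E)$, then $|\ln|R_{ij}||\ge cq$ and $g_{ij}\to0$. So \eqref{grad} is at most $2q^2e^{-cq}$. If $y_i(E)=y_j(E)$, we use $-g_{ij}\le q\Delta_n+D^2\ln2$. Then \eqref{grad} is at most $e^{-(\sigma/3-\Delta(E))q+o(q)}$. Both bounds tend to $0$, so $\nabla\Delta_n(E)\to0$, as claimed.

\medskip
By Step 3, the $W^{1,1}_{\rm loc}$ function $\min(\Delta,\sigma/3)$ has zero gradient. It is therefore constant on the connected set $\Omega$, which contradicts \eqref{two}.\qed

\section{Proof of Theorem \ref{crit}}

Fix $E\in\R$. If $\beta<\infty$, then by \eqref{up} there are $J\ge1$ and $0<r_0<r$ such that, for all large $n$,
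\begin{equation}\label{tail}
\sum_{|j|>J}|a_{n,j}(E)|e^{|j|qr_0}\le1/q_{n+1}.
\end{equation}
For a trigonometric polynomial this holds with $J=D$, even if $\beta=\infty$.

Part (3) of the theorem follows at once from Lemma \ref{per}. The upper bound is \eqref{up}, applied at any $y\ge0$ with $L(E,y)=0$. For the lower bound, $L(E,y)=\kappa(y-\gamma(E))$ just to the right of $\gamma(E)$. So \eqref{vertex} gives $\frac1q\ln|a_{n,\kappa}(E)|\to-\kappa\gamma(E)$.

\subsection{A Gordon lemma on the dual side.}
We apply the Cayley--Hamilton theorem to the $2\times2$ cocycle $A_E$, and read the result in Fourier space. This gives part (2).

\begin{Proposition}\label{gordon}
Assume that $\beta<\infty$ or that $V$ is a trigonometric polynomial. If $E$ is an eigenvalue of some $\cL_\varphi$, then $L(E)=0$ and $\tau(E)\le0$.
\end{Proposition}

\begin{proof}
Shifting the phase by a multiple of $\alpha$, we may assume that the eigenfunction has $\psi_0=1$. Let $U$ be as in \eqref{bloch}. All forward and backward iterates of $U$ have the same $L^2$ norm. If $L(E)>0$, this contradicts Oseledets' theorem and Fatou's lemma. So $L(E)=0$.

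By \eqref{tel}, both $A_E^{(q)}(\theta)$ and $A_E^{(q)}(\theta-q\alpha)$ are within $\epsilon_n=e^{o(q)}/q_{n+1}$ of $\widetilde A_E^{(q)}(\theta)$. We may take $\epsilon_n\ge q/q_{n+1}$. Since these matrices have determinant one,
$$
A_E^{(q)}(\theta)+A_E^{(q)}(\theta-q\alpha)^{-1}=P_n(E,e(q\theta))I+O(\epsilon_n).
$$
Apply this to $U(\theta)$, use \eqref{bloch}, and take the $k$-th Fourier coefficient of the first component. With $d_k=2\cos2\pi q(\varphi+k\alpha)-a_{n,0}$, and using \eqref{tail}, we obtain
\begin{equation}\label{ren}
d_k\psi_k=\sum_{0<|j|\le J}a_{n,j}\psi_{k-jq}+O(\epsilon_n),\qquad k\in\Z .
\end{equation}

Let $M_n=\max_{0<|j|\le J}|a_{n,j}|$, attained at $j=j_n$. Recall that $\psi_m\to0$ as $|m|\to\infty$. Taking $k=0$ in \eqref{ren} gives $|d_0|\le o(1)M_n+C\epsilon_n$. For $k=j_nq$ we have $|d_k-d_0|\le CJq/q_{n+1}$. So \eqref{ren} at this $k$ gives
$$
M_n\le o(1)M_n+C\epsilon_n .
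$$
Hence $M_n\le C\epsilon_n$. Together with \eqref{tail}, this gives $\tau(E)\le0$.
\end{proof}

\subsection{Reducibility.}

\begin{Proposition}\label{red}
Let $\beta<\infty$, $L(E)=0$, $\tau(E)<0$ and $\rho=\rho(E)\in\mathcal D$. Then $(\alpha,A_E)$ is analytically conjugate over $\T$ to $R_\rho$. In particular, $E$ is an eigenvalue of $\cL_{\rho}$ and of $\cL_{-\rho}$, with exponentially decaying eigenfunctions.
\end{Proposition}

\begin{proof}
By \eqref{tail} and $\tau(E)<0$, for small $s>0$ and large $n$,
\begin{equation}\label{flat}
|P_n(E,z^q)-a_{n,0}|\le2/q_{n+1},\qquad|\ln|z||\le s .
\end{equation}
Since $|a_{n,0}|\le e^{o(q)}$, \eqref{low} gives $L(E,y)=0$ for $|y|\le s$. So $E$ is subcritical. Let $B$ and $\phi$ be given by Proposition \ref{rot}. Decrease $s$ so that they are holomorphic near $|\ln|z||\le2s$.

It suffices to solve $\chi(\theta+\alpha)-\chi(\theta)=\phi(\theta)-\rho$ analytically. We must therefore show that
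$$
\chi_k=\frac{\phi_k}{e(k\alpha)-1}
$$
decays exponentially, where $\phi_k$ are the Fourier coefficients of $\phi$. Let $q_n\le|k|<q_{n+1}$. By \eqref{cf}, $|\chi_k|\le Cq_{n+1}e^{-2s|k|}$. This is enough if $q_{n+1}\le e^{sq}$ or if $|k|>q_{n+1}/2$. Assume that neither holds.

Put $\phi^{(q)}(\theta)=\sum_{0\le l<q}\phi(\theta+l\alpha)$. Its Fourier coefficient of order $m\ne0$ is $\chi_m(e(mq\alpha)-1)$. This is at most $C|m|q|\phi_m|/q_{n+1}$ in modulus for $|m|<q$, and always at most $q|\phi_m|$. Hence $|\phi^{(q)}-q\rho|\le Cqe^{-sq}$ on $|\ln|z||\le s$. On the same annulus, by \eqref{tel} and \eqref{flat},
$$
2\cos2\pi\phi^{(q)}=\tr A_E^{(q)}+O(1/q_{n+1})=a_{n,0}+O(e^{o(q)}/q_{n+1}).
$$
Since $\|2q\rho\|_\T\ge q^{-2}$, the function $2\cos2\pi x$ is invertible on the disc $|x-q\rho|\le Cqe^{-sq}$, and its inverse is $q^2$-Lipschitz. So $\phi^{(q)}$ is constant up to $e^{o(q)}/q_{n+1}$ on the annulus. By Cauchy's estimate,
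$$
|\chi_k|\,|e(kq\alpha)-1|\le e^{o(q)-s|k|}/q_{n+1}.
$$
As $|k|\le q_{n+1}/2$, \eqref{cf} gives $|e(kq\alpha)-1|\ge1/q_{n+1}$. Thus $|\chi_k|\le e^{-s|k|/2}$ for large $|k|$.

So $BR_\chi$ conjugates the cocycle to $R_\rho$. Applying it to the eigenvectors of $R_\rho$ gives analytic solutions of \eqref{bloch} with $\varphi=\pm\rho$.
\end{proof}

\subsection{Completeness.}
We prove part (1) by a variant of the counting arguments of \cite{AYZ,JK1}. Let
$$
S=\{E:L(E)=0,\ \tau(E)<0\},\qquad G=\{\pm\rho(E):E\in S,\ \rho(E)\in\mathcal D\}\subset\T .
$$
Then $G$ has Lebesgue measure $|G|=N(S)$. For $\varphi\in G$, let $E(\varphi)$ be the unique energy with $\rho=\pm\varphi$, and let $\Pi(\varphi)$ be the spectral projection of $\cL_\varphi$ on $\{E(\varphi)\}$. Both are Borel in $\varphi$, and $\tr\Pi(\varphi)\ge1$ by Proposition \ref{red}.

If $2\varphi\notin\alpha\Z+\Z$, the energies $E(\varphi+k\alpha)$ with $\varphi+k\alpha\in G$ are distinct. Also $\cL_{\varphi+k\alpha}$ is a translate of $\cL_\varphi$. Using \eqref{dos}, we get
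\begin{align*}
N(S)=\int_\T\mu_\varphi(S)\,d\varphi
&\ge\int_\T\ \sum_{k:\,\varphi+k\alpha\in G}\mu_\varphi(\{E(\varphi+k\alpha)\})\,d\varphi\\
&=\int_G\ \sum_{k\in\Z}\langle\delta_k,\Pi(\varphi)\delta_k\rangle\,d\varphi\ \ge\ |G|=N(S).
\end{align*}
Both inequalities are therefore equalities. The second shows that $\Pi(\varphi)$ has rank one for almost every $\varphi\in G$, so its range is spanned by the decaying eigenfunction. The first shows that $\mu_\varphi|_S$ is carried by the energies $E(\varphi+k\alpha)$ for almost every $\varphi$. Applying this to all phases $\varphi+m\alpha$ gives the same conclusion for every $\delta_m$. This completes the proof of Theorem \ref{crit}.\qed

\section{Proof of Theorem \ref{main}}

We first transfer simplicity from complex energies to the real axis. Let
$$
\Sigma_*=\{E\in\R:L(E)=0,\ \gamma(E)<r\}.
$$
Call $E\in\C_+$ \emph{simple} if $L(E,\cdot)$ has slope $1$ on some subinterval of $(0,r)$.

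\begin{Lemma}\label{boundary}
If every point of $\Sigma_*$ is a limit of simple energies, then $\tau\ge\beta-\gamma$ on $\Sigma_*$ outside a polar set.
\end{Lemma}

\begin{proof}
Along a subsequence with $q_n^{-1}\ln q_{n+1}\to\beta$, define
$$
w(E)=\limsup\frac1{q_n}\ln|a_{n,1}(E)|,\qquad E\in\C .
$$
The functions on the right are subharmonic and locally uniformly bounded above. By the Brelot--Cartan theorem \cite[Section 3.4]{R}, $w$ agrees with its upper semicontinuous regularization $w^*$ outside a polar set.

If $E$ is simple, then $L(E,y)=L(E)+y-\gamma(E)>0$ just to the right of $\gamma(E)$. So \eqref{vertex} gives $w(E)=L(E)-\gamma(E)$.

Now let $E_0\in\Sigma_*$ and $\gamma(E_0)<s<r$. By continuity, $L(E,s)>L(E)$ near $E_0$, and so $\gamma(E)<s$ there. Approaching $E_0$ through simple energies, we get $w^*(E_0)\ge-s$. Hence $w^*\ge-\gamma$ on $\Sigma_*$. At the points of $\Sigma_*$ where $w=w^*$, we conclude that $\tau\ge\beta+w\ge\beta-\gamma$.
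\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}.}
If $E\in\Sigma$ and $\gamma(E)>\beta$, then $\beta<\infty$, and $L(E)=0$ by (L3). Also $\tau(E)<0$ by Theorem \ref{crit}(3). So (1) follows from Theorem \ref{crit}(1).

For the remaining statements we may assume $\beta>0$. By Theorem \ref{simple}, simple energies are dense in $\C_+$. Let $\mathcal E$ be a Borel polar set as in Lemma \ref{boundary}. Suppose $E$ is an eigenvalue of some $\cL_\varphi$ and $\gamma(E)<\beta$. By Proposition \ref{gordon}, $E\in\Sigma_*$ and $\tau(E)\le0<\beta-\gamma(E)$. So $E\in\mathcal E$, which proves the last assertion.

Since $N(\mathcal E)=0$, \eqref{dos} shows that for almost every $\varphi$ we have $\mu_{\varphi+m\alpha}(\mathcal E)=0$ for all $m\in\Z$. For such $\varphi$, the operator has no eigenvalue in $\mathcal E$.

It remains to exclude absolutely continuous spectrum where $\gamma>0$. We use the Ishii--Pastur argument. At such an energy all exponents of \eqref{lr} are nonzero \cite{GJYZ}. By Oseledets' theorem, for almost every $\varphi$ there is no nonzero polynomially bounded solution. By Fubini's theorem, for almost every $\varphi$ the generalized eigenvalues in $\{\gamma>0\}$ form a Lebesgue null set. Since generalized eigenvalues carry the spectral measures, (2) follows.\qed

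\medskip
\noindent\textbf{Proof of Corollary \ref{generic}.}
By (L1) and (L2), the condition that $L(E,\cdot)$ has a given slope near a given $y$ is open in $V$. Let $U\subset\C_+$ be an open disc with rational centre and radius, and let $s\in(0,r)$ be rational. Let $\mathcal G_{U,s}$ be the set of $V\in X_r$ for which some $E\in U$ is simple or has $\gamma(E)>s$. This set is open. By Theorem \ref{simple} it contains all primitive trigonometric polynomials, so it is dense.

Let $V$ belong to every $\mathcal G_{U,s}$, let $E_0\in\Sigma_*$, and take a rational $s\in(\gamma(E_0),r)$. Near $E_0$ we have $\gamma<s$, so $E_0$ is a limit of simple energies. Thus Lemma \ref{boundary} applies, and the statements on localization and eigenvalues follow as above.\qed

\medskip
\noindent\textbf{Proof of Corollary \ref{dyn}.}
The first statement follows from Theorem \ref{crit}(3) and Proposition \ref{red}.

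For the second, suppose that $E\in\Sigma$ and that the cocycle is conjugate to a constant over $\R/2\Z$. The constant is not hyperbolic, so \eqref{bloch} has a nonzero $2$-periodic solution for some real $\varphi$. Its $1$-periodic part is a solution. So is its antiperiodic part multiplied by $e(\theta/2)$, with phase $\varphi-\alpha/2$. Hence $E$ is an eigenvalue of one of the operators \eqref{lr}, and the last assertion of Theorem \ref{main} applies.\qed

\end{document}
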